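\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\title{\Large\bf Pointwise error estimates for monotone finite volume
approximations of multidimensional scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove pointwise error estimates, valid after shocks form, for
explicit monotone finite volume schemes on unstructured meshes. The flux is any
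Lipschitz function and the dimension is arbitrary. Up to a Gaussian remainder,
the numerical solution lies between the entropy solutions issued from the local
infimum and the local supremum of the initial datum $u^0$. For Lipschitz data
these may be replaced by $u^0\pm C(h|\log h|)^{1/2}$, and we show that this
order, logarithm included, is optimal. For genuinely nonlinear fluxes we deduce
uniform convergence on compact sets which avoid the jump set, and an error of
order $(h|\log h|)^{1/2}$ near every classical characteristic, whatever the
singularities of the solution elsewhere.
\end{abstract}

{\bf AMS Class. Numbers.} 35L65; 65M08; 65M15

\section{Introduction}

We study the error that a monotone scheme for a scalar conservation law makes at
a given point, in several space dimensions and in the presence of shocks.

Let the flux $A:\R\to\R^N$ satisfy
\begin{equation}\label{flux}
|A(a)-A(b)|\le\Lambda|a-b|\quad\text{for all }a,b\in\R,
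\end{equation}
and, for $u^0\in L^\infty(\R^N)$, let $u(\cdot,t)=S(t)u^0$ be the entropy
solution of
\begin{equation}\label{scl}
\begin{cases}
u_t+\dv A(u)=0&\text{in }\ \R^N\times(0,\infty),\\
u=u^0&\text{on }\ \R^N\times\{0\}.
\end{cases}
\end{equation}
We denote by $u_h$ the approximation computed by a monotone finite volume scheme
on a mesh of size $h$.

The classical error estimates are in $L^1$. For data of bounded variation,
Kuznetsov \cite{Kuz} obtained the order $h^{1/2}$ on Cartesian grids. Cockburn,
Coquel and LeFloch \cite{CCL} and Vila \cite{Vila} obtained $h^{1/4}$ on
unstructured meshes; see also Bouchut and Perthame \cite{BP} and Eymard,
Gallou\"et and Herbin \cite{EGH}. Such estimates do not locate the error. They
allow, for example, thin spikes of height one where $u$ is smooth.

The pointwise estimates with shocks that we know of are one-dimensional. They
require either a convex flux and a one-sided Lipschitz bound, as in Tadmor
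\cite{Tad} and Nessyahu and Tadmor \cite{NT}, or a piecewise smooth solution, as
in Engquist and Sj\"ogreen \cite{ES} and Tadmor and Tang \cite{TT}. On
unstructured meshes the closest results are those of Merlet \cite{Mer} and
Delarue and Lagouti\`ere \cite{DL}. They give the order $h^{1/2-\varepsilon}$ in
$L^\infty$, for every $\varepsilon>0$, for linear transport with Lipschitz data,
where no discontinuity appears.

Once $u$ has a shock, $\|u_h-u\|_\infty$ does not in general tend to zero. The
estimate that survives puts the error in the initial condition. For Lipschitz
data and bounded times we prove that
\begin{equation}\label{intro}
S(t)(u^0-\delta_h)-Ch\ \le\ u_h(\cdot,t)\ \le\ S(t)(u^0+\delta_h)+Ch,
\qquad \delta_h=C(h|\log h|)^{1/2},
\end{equation}
and that the order of $\delta_h$ cannot be improved. Nothing is assumed about the
convexity of $A$ or the structure of $u$, and there is a version for all bounded
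data. To our knowledge \eqref{intro} is new even on Cartesian grids.

It is useful to keep in mind Brenier's formulation \cite{Bre} of \eqref{scl}, in
which an ordered family of solutions, such as $(S(t)(u^0+\delta))_{\delta\in\R}$,
is viewed as the family of level sets of one function. Then \eqref{intro}
resembles a maximum norm estimate for that function, like the estimate of
Crandall and Lions \cite{CL} for Hamilton-Jacobi equations.

Since the two barriers in \eqref{intro} are exact solutions, the regularity theory
of \eqref{scl} can be applied to them. For genuinely nonlinear fluxes,
Silvestre \cite{Sil} showed that $u$ is continuous outside the jump set of
De Lellis, Otto and Westdickenberg \cite{DOW}. We prove that the scheme converges
at all these points, and that the errors made at shocks do not degrade the rate
along classical characteristics.

The difficulty is that, on an unstructured mesh, the scheme is neither
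translation invariant nor consistent in the sense of finite differences. The
doubling of variables then produces error terms of size a power of $h$. To
control a single cell we need a remainder much smaller than the volume of that
cell, so these terms must be removed altogether.

To this end we compare $u_h$ with the solution of a conservation law with a small
nonlocal diffusion, of the type studied by Schochet and Tadmor \cite{ST}. The
kernel is chosen so that the entropy dissipation of this auxiliary solution,
evaluated at the value of $u_h$, absorbs the consistency error in every cell.
Terms where the dissipation of one solution is evaluated at the value of another
appear in Perthame's uniqueness proof \cite{Per}, and keeping the dissipation in
order to absorb cross terms goes back to Carrillo \cite{Car}. The doubling of
the space and time variables is that of Kruzhkov \cite{Kru} and Kuznetsov
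\cite{Kuz}. The Gaussian bound comes from optimizing an exponential weight, as
in Davies \cite{Dav}.

In Section \ref{sec:review} we recall the facts we need about \eqref{scl} and the
scheme. The results are stated in Section \ref{sec:results}. Section
\ref{sec:nonlocal} contains the main estimate, and the theorems are proved in
Sections \ref{sec:proof} and \ref{sec:gnl}. The example showing optimality is in
Section \ref{sec:log}.

\section{Review of entropy solutions and monotone schemes}\label{sec:review}

For $v\in L^\infty(\R^N)$ and $r>0$ we set
\[
\ov v_r(x)=\esssup_{B(x,r)}v\qquad\text{and}\qquad \un v_r(x)=\essinf_{B(x,r)}v .
\]
The semigroup $S$ commutes with translations and satisfies (see \cite{Kru,BK})
\begin{equation}\label{local}
\int_{B(x,R)}(S(t)v-S(t)\tilde v)_+\le\int_{B(x,R+\Lambda t)}(v-\tilde v)_+ .
\end{equation}
Hence it preserves order and
\begin{equation}\label{speed}
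\un v_r\le S(t)v\le\ov v_r\quad\text{a.e., whenever }r>\Lambda t .
\end{equation}

We also use the theory with a source term, which we quote from \cite{Kru,BK}.

\begin{proposition}\label{prop:source}
Assume \eqref{flux}, $w^0\in(L^1\cap L^\infty)(\R^N)$ and
$g\in(L^1\cap L^\infty)(\R^N\times(0,T))$. The equation $w_s+\dv A(w)=g$ has a
unique bounded entropy solution $w\in C([0,T];L^1(\R^N))$ with datum $w^0$. It
satisfies $\|w\|_\infty\le\|w^0\|_\infty+T\|g\|_\infty$ and, for all $k\in\R$ and
in the sense of distributions,
\begin{equation}\label{entropy}
\partial_s(k-w)_++\dv\big[\one_{w<k}(A(k)-A(w))\big]\le-\one_{w<k}\,g .
\end{equation}
If $\tilde w$ corresponds to $(\tilde w^0,\tilde g)$, then
\begin{equation}\label{kato}
\int(w-\tilde w)_+(\cdot,t)\le\int(w^0-\tilde w^0)_+
+\int_0^t\!\!\int\vartheta\,(g-\tilde g)
\end{equation}
for some measurable $\vartheta$ with
$\one_{w>\tilde w}\le\vartheta\le\one_{w\ge\tilde w}$.
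\end{proposition}

We turn to the scheme. A mesh is a locally finite partition of $\R^N$ into
bounded Lipschitz polyhedra $K$, of diameter $h_K$, with $h=\sup_Kh_K<\infty$. We
write $L\sim K$ if $L\neq K$ and $\sigma_{KL}=\partial K\cap\partial L$ has
positive area $|\sigma_{KL}|$. Each such face is flat, with unit normal
$\nu_{KL}$ pointing from $K$ to $L$. We assume that, for some $\alpha\in(0,1)$,
\begin{equation}\label{mesh}
|K|\ge\alpha h_K^N,\qquad \alpha|\partial K|\le h_K^{N-1},\qquad
\alpha h_L\le h_K\ \text{ if }L\sim K .
\end{equation}
The mesh need not be quasi-uniform.

The numerical fluxes $F_{KL}(a,b)$ satisfy
\begin{equation}\label{numflux}
\begin{cases}
F_{KL}\text{ is nondecreasing in $a$, nonincreasing in $b$, and
$\Lambda$-Lipschitz in each},\\
F_{KL}(a,b)=-F_{LK}(b,a)\quad\text{and}\quad F_{KL}(a,a)=A(a)\cdot\nu_{KL}.
\end{cases}
\end{equation}
The Godunov, Engquist-Osher and Lax-Friedrichs fluxes are examples. The time step
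$\tau>0$ obeys the CFL condition
\begin{equation}\label{cfl}
2\Lambda\tau|\partial K|\le(1-\alpha)|K|\quad\text{for all }K,
\end{equation}
and the scheme is
\begin{equation}\label{scheme}
u_K^{n+1}=u_K^n-\frac{\tau}{|K|}\sum_{L\sim K}|\sigma_{KL}|F_{KL}(u_K^n,u_L^n),
\qquad u_K^0=\frac1{|K|}\int_Ku^0 .
\end{equation}
With $t_n=n\tau$, we set $u_h(x,t)=u_h^n(x)=u_K^n$ for $x\in K$ and
$t\in[t_n,t_{n+1})$.

The divergence theorem gives $\sum_{L\sim K}|\sigma_{KL}|\nu_{KL}=0$ and
$N|K|\le h_K|\partial K|$. Thus constants solve the scheme, and
$\Lambda\tau\le h_K$. Moreover $u_K^{n+1}$ is a nondecreasing function of the
values at step $n$.

Unless otherwise stated, $C$ and $c$, with or without subscripts, are positive
constants depending only on $N$ and $\alpha$.

The next statement is a weighted form of the contraction property of Crandall and
Majda \cite{CM}.

\begin{proposition}\label{prop:weight}
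Assume \eqref{mesh}--\eqref{cfl}. There is $C_1\ge1$ with the following property.
If $0<\lambda\le1/h$ and $\phi\in L^1(\R^N)$ satisfies
$0<\phi(x)\le e^{\lambda|x-y|}\phi(y)$ for all $x,y$, then any two bounded
solutions of the scheme satisfy
\[
\int\phi\,(u_h^n-\tilde u_h^n)_+\le e^{C_1\Lambda\lambda t_n}
\int\phi\,(u_h^0-\tilde u_h^0)_+ .
\]
\end{proposition}

\begin{proof}
Let $P_K^n=(u_K^n-\tilde u_K^n)_+$. One step of the scheme applied to
$\max(u^n_h,\tilde u^n_h)$ gives a function above
$\max(u_h^{n+1},\tilde u_h^{n+1})$. Therefore
\[
|K|(P_K^{n+1}-P_K^n)\le-\tau\sum_{L\sim K}|\sigma_{KL}|Q_{KL},
\]
where
$Q_{KL}=F_{KL}(\tilde u_K^n+P_K^n,\tilde u_L^n+P_L^n)
-F_{KL}(\tilde u_K^n,\tilde u_L^n)$.
Note that $Q_{KL}=-Q_{LK}$ and $|Q_{KL}|\le\Lambda(P_K^n+P_L^n)$.

By \eqref{mesh}, the cell averages of $\phi$ satisfy
$|\phi_K-\phi_L|\le C\lambda h_K\phi_K$ for $L\sim K$, and
$h_K|\partial K|\le C|K|$. Multiplying by $\phi_K$ and summing we get
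\[
\sum_K|K|\phi_K(P_K^{n+1}-P_K^n)
\le\Lambda\tau\sum_K\sum_{L\sim K}|\sigma_{KL}|\,|\phi_K-\phi_L|P_K^n
\le C_1\Lambda\lambda\tau\sum_K|K|\phi_KP_K^n .
\]
All the sums converge absolutely by \eqref{cfl}, and the claim follows.
\end{proof}

\section{Pointwise error estimates}\label{sec:results}

Throughout we assume \eqref{flux} and \eqref{mesh}--\eqref{cfl}, and we write
$\omega=\esssup u^0-\essinf u^0$.

Our main theorem holds for every bounded datum.

\begin{theorem}\label{th:main}
Let $u^0\in L^\infty(\R^N)$. For all $t\ge0$, $r>0$ and all cells $K$,
\[
S(t)\un u^0_r-\varepsilon\ \le\ u_h(\cdot,t)\ \le\ S(t)\ov u^0_r+\varepsilon
\quad\text{a.e. in }K,
\]
where
\[
\varepsilon=C\omega\Big(\frac{\Lambda t+r+h}{h_K}\Big)^N
\exp\Big(-\frac{c\,r^2}{h(\Lambda t+r)}\Big).
\]
\end{theorem}

For the remaining statements we exclude cells which are smaller than every power
of $h$. That is, we assume that, for some $p\ge1$,
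\begin{equation}\label{graded}
h\le1/2\qquad\text{and}\qquad h_K\ge h^p\ \text{ for all }K .
\end{equation}
The notation $h\to0$ refers to any sequence of meshes, numerical fluxes and time
steps with the same $\alpha$, $\Lambda$ and $p$.

\begin{theorem}\label{th:lip}
Assume \eqref{graded} and let $T>0$. There is $C_*=C_*(N,\alpha,\Lambda,p,T)$ such
that, if $u^0$ is bounded and Lipschitz and
$\delta_h=C_*\|Du^0\|_\infty(h|\log h|)^{1/2}$, then, for all $t\in[0,T]$,
\begin{equation}\label{sandwich}
S(t)(u^0-\delta_h)-\omega h\ \le\ u_h(\cdot,t)\ \le\ S(t)(u^0+\delta_h)+\omega h
\quad\text{a.e. in }\R^N.
\end{equation}
In addition, for every $t$ and almost every $x$,
\begin{equation}\label{ae}
|u_h(x,t)-u(x,t)|=o\big(h^{1/2}|\log h|^2\big)\quad\text{as }h\to0 .
\end{equation}
\end{theorem}

By \eqref{local}, the gap between the two barriers is of order $\delta_h$ in
$L^1_{\rm loc}$, and the same barriers serve for all meshes of size $h$. We also
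remark that \eqref{sandwich}, applied to the data $u^0\pm\delta_h$, encloses the
exact solution between two computed ones, up to $\omega h$.

Next we compare $u_h$ with $u$ at every point. We use the genuine nonlinearity
condition of \cite{Sil}. It requires that $A\in C^2$ and that, for a compact
interval $I$ containing the values of $u^0$ and some $M,\theta>0$,
\begin{equation}\label{gnl}
\big|\{\xi\in I:\ |z_0+A'(\xi)\cdot z|<\delta\}\big|\le M\delta^\theta
\quad\text{for all }\delta>0\text{ and all unit }(z_0,z)\in\R^{1+N}.
\end{equation}
Let $u_*$ and $u^*$ be the essential lower and upper limits of $u$ in space and
time. By \cite{Sil}, they coincide outside the jump set $\mathcal J$ of
\cite{DOW}, which is rectifiable and of codimension one. There we identify $u$
with their common value.

\begin{theorem}\label{th:unif}
Assume \eqref{graded} and \eqref{gnl}, and let $u^0$ be bounded and continuous at
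almost every point. If $t>0$ and $(x_h,s_h)\to(x,t)$ as $h\to0$, then
\[
u_*(x,t)\le\liminf_{h\to0}u_h(x_h,s_h)\le\limsup_{h\to0}u_h(x_h,s_h)\le u^*(x,t).
\]
In particular, $u_h\to u$ uniformly on every compact subset of
$(\R^N\times(0,\infty))\setminus\mathcal J$.
\end{theorem}

We call a segment $\{(x_0+tA'(\xi),t):0\le t\le T\}$ a classical characteristic if
$u$ is Lipschitz in a neighborhood of it in $\R^N\times[0,\infty)$ and equals
$\xi$ on it.

\begin{theorem}\label{th:char}
Under the assumptions of Theorem \ref{th:unif}, every classical characteristic
has a neighborhood $U$ in $\R^N\times[0,T]$ such that
\begin{equation}\label{rate}
\|u_h-u\|_{L^\infty(U)}=O\big((h|\log h|)^{1/2}\big)\quad\text{as }h\to0 .
\end{equation}
If $A\in C^2$ and $u$ is bounded and Lipschitz in all of $\R^N\times[0,T]$, then
\eqref{rate} holds with $U=\R^N\times[0,T]$, and \eqref{gnl} is not needed.
\end{theorem}

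The optimality proved in Section \ref{sec:log} concerns \eqref{sandwich} in the
class of Lipschitz fluxes. We do not claim that \eqref{ae} and \eqref{rate} are
optimal.

\section{Estimates for a nonlocal approximation}\label{sec:nonlocal}

After rescaling time, we assume from here to the end of Section \ref{sec:gnl} that
$\Lambda=1$.

Fix $\lambda>0$ with $\lambda h\le c_0:=\min(\log(1+\alpha),1/C_1)$. Let $\rho$ be
the probability density on $\R^N$ proportional to
$\exp(-(1+\lambda^2|z|^2)^{1/2})$. Then $\log\rho$ is concave and
\begin{equation}\label{rho}
|D\rho|\le\lambda\rho,\qquad
\rho(z+e)\le(1+\alpha)\rho(z)\ \text{ for }|e|\le h,\qquad
\int_{|z|>r}\rho\le Ce^{-\lambda r/2}.
\end{equation}
For $f,g\in L^1(\R^N)$ we define
\[
\cE(f,g)=\iint\rho(x-y)\,(f(x)-g(y))_+\,dx\,dy .
\]

The goal of this section is the following estimate. Its essential feature is that
there is no additive error term.

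\begin{theorem}\label{th:master}
Let $u^0$, $w^0$ and $v^0$ be nonnegative, bounded and compactly supported. Then,
for all $n\ge0$,
\[
\cE\big(u_h^n,S(t_n)v^0\big)\le Ce^{C\lambda^2ht_n}
\big[\cE(u_h^0,w^0)+\cE(w^0,v^0)\big].
\]
\end{theorem}

We first introduce the auxiliary equation. Let
\[
\cL f(y)=\int\big(f(y+e)-f(y)\big)J(e)\,de,\qquad
J(e)=\frac{12\,\alpha^{-3}}{\max(|e|,\tau)^{N+1}}\,\one_{|e|\le h}.
\]
Since $\tau\le h_K\le h$, it follows from \eqref{mesh} that
\begin{equation}\label{J}
J(e)\ge12\,\frac{|\partial K|}{|K|^2}\ \text{ for }|e|\le h_K,
\qquad\text{and}\qquad\int|e|^2J(e)\,de\le Ch .
\end{equation}
The concavity of $\log\rho$ gives
$\rho(z+e)+\rho(z-e)\le2\rho(z)\cosh(\lambda|e|)$. As $J$ is even and
$\lambda h\le1$, we obtain
\begin{equation}\label{Lrho}
\cL\rho\le\gamma\rho,\qquad
\gamma:=\lambda^2\int|e|^2J(e)\,de\le C\lambda^2h .
\end{equation}

Let $w$ be the entropy solution of
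\begin{equation}\label{nonlocal}
w_s+\dv A(w)=\cL w\ \text{ in }\R^N\times(0,\infty),\qquad w(\cdot,0)=w^0 .
\end{equation}
Since $J\in L^1$, the operator $\cL$ is bounded on $L^1$ and on $L^\infty$. Hence
$w$ is obtained from Proposition \ref{prop:source} by a fixed point argument on
successive intervals of length $1/(4\|J\|_1)$. Applying \eqref{kato} to the pair
$(0,w)$ and using convexity, we find
$\int(-w)_+(\cdot,t)\le\int_0^t\!\int\cL[(-w)_+]=0$. Thus $w\ge0$.

Next we identify the entropy dissipation of $w$. For $k,a,b\in\R$ let
\[
d_k(a,b)=|b-k|\,|\one_{a<k}-\one_{b<k}|,\qquad
D_k(a,b)=|a-b|\,|\one_{a<k}-\one_{b<k}| .
\]
Considering the four possible cases, one checks that
\begin{equation}\label{identity}
-\one_{a<k}(b-a)=(k-b)_+-(k-a)_+-d_k(a,b),\qquad
D_k(a,b)=d_k(a,b)+d_k(b,a).
\end{equation}
Omitting the dependence on $s$, we set
\begin{align*}
\eta(x,k)&=\int\rho(x-y)(k-w(y))_+\,dy,\\
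q(x,k)&=\int\rho(x-y)\one_{w(y)<k}\big(A(k)-A(w(y))\big)\,dy,\\
m(x,k)&=\iint\rho(x-y)J(e)\,d_k\big(w(y),w(y+e)\big)\,de\,dy\ \ge0 .
\end{align*}
We convolve \eqref{entropy}, with $g=\cL w$, with $\rho$, and we use
\eqref{identity} and \eqref{Lrho}. This yields, for all $x$ and $k$ and in the
sense of distributions in $s$,
\begin{equation}\label{eta}
\partial_s\eta+\dv_xq\le\gamma\eta-m .
\end{equation}

The change of variables $(y,e)\mapsto(y+e,-e)$ and \eqref{rho} show that exchanging
the arguments of $d_k$ in the definition of $m$ gives at most $2m$. Therefore
\begin{equation}\label{mlower}
3\,m(x,k)\ge\iint\rho(x-y)J(e)\,D_k\big(w(y),w(y+e)\big)\,de\,dy .
\end{equation}

We now compare the scheme with $w$, keeping their time variables independent.

\begin{proposition}\label{prop:key}
The continuous functions $E^n(s)=\cE(u_h^n,w(\cdot,s))$ satisfy, in the sense of
distributions on $(0,\infty)$,
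\begin{equation}\label{key}
\frac{E^{n+1}-E^n}{\tau}+\partial_sE^{n+1}\le\gamma E^{n+1}.
\end{equation}
\end{proposition}

\begin{proof}
Write $a_K=u_K^n$ and $k_K=u_K^{n+1}$, so that
$E^{n+1}=\sum_K\int_K\eta(x,k_K)\,dx$. Since $w\ge0$, a cell with $a_K=k_K=0$
contributes nothing to the sums over $K$ below. These sums are therefore finite.

We begin with the increment in $n$. For $\xi,\xi'\in\R$ let
\[
R_K(\xi',\xi)=\one_{\xi'<k_K}(\xi-a_K)_++\one_{\xi'\ge k_K}(a_K-\xi)_+ .
\]
Then
\begin{gather}
(k_K-\xi)_+-(a_K-\xi)_+=\one_{\xi<k_K}(k_K-a_K)-R_K(\xi,\xi),\label{R1}\\
R_K(\xi',\xi)\le R_K(\xi,\xi)+R_K(\xi',\xi')+D_{k_K}(\xi',\xi).\label{R2}
\end{gather}
To see \eqref{R2}, note that its left side equals $R_K(\xi,\xi)$ if
$\one_{\xi'<k_K}=\one_{\xi<k_K}$. Otherwise it is at most
$R_K(\xi',\xi')+|\xi-\xi'|$.

We introduce
\begin{align*}
\theta_K(z)&=\frac1{|K|}\int_K\one_{w(x'-z)<k_K}\,dx'\ \in[0,1],\\
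\bar R_K(x)&=\int\rho(x-y)R_K(w(y),w(y))\,dy,\\
\bar D_K(x)&=\int_{|e|\le h_K}\int\rho(x-y)D_{k_K}\big(w(y),w(y+e)\big)\,dy\,de .
\end{align*}
From \eqref{R1}, \eqref{scheme} and $\sum_L|\sigma_{KL}|\nu_{KL}=0$ we get
\[
\frac{E^{n+1}-E^n}{\tau}
=-\sum_K\sum_{L\sim K}|\sigma_{KL}|\big(F_{KL}(a_K,a_L)-A(k_K)\cdot\nu_{KL}\big)
\int\rho\,\theta_K\,dz-\frac1\tau\sum_K\int_K\bar R_K .
\]

For the derivative in $s$, we take $k=k_K$ in \eqref{eta} and integrate over $K$.
In view of \eqref{mlower} and \eqref{J},
\[
\partial_sE^{n+1}-\gamma E^{n+1}
\le-\sum_K\sum_{L\sim K}\int_{\sigma_{KL}}q(x,k_K)\cdot\nu_{KL}\,dS(x)
-4\sum_K\frac{|\partial K|}{|K|^2}\int_K\bar D_K .
\]

In what follows $x\in\partial K$, $x'\in K$, and we abbreviate $\xi=w(x-z)$ and
$\xi'=w(x'-z)$. No trace of $w$ is involved, because we always integrate in $z$.
We also set
\[
G_{KL}=F_{KL}(a_K,a_L)-F_{KL}(\xi,\xi)=-G_{LK}\quad\text{for }x\in\sigma_{KL}.
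\]
Adding the two relations above we arrive at
\begin{equation}\label{split}
\frac{E^{n+1}-E^n}{\tau}+\partial_sE^{n+1}-\gamma E^{n+1}
\le{\bf I}+{\bf II}
-\sum_K\int_K\Big(\frac1\tau\bar R_K+4\frac{|\partial K|}{|K|^2}\bar D_K\Big),
\end{equation}
where
\begin{align*}
{\bf I}&=-\sum_K\sum_{L\sim K}\int_{\sigma_{KL}}\int\rho(z)\,\theta_K\,G_{KL}
\,dz\,dS(x),\\
{\bf II}&=\sum_K\sum_{L\sim K}\int_{\sigma_{KL}}\int\rho(z)
(\theta_K-\one_{\xi<k_K})\big(A(k_K)-A(\xi)\big)\cdot\nu_{KL}\,dz\,dS(x).
\end{align*}

In ${\bf I}$ we group the two contributions of each face. By \eqref{numflux},
$G_{KL}\le(a_K-\xi)_++(\xi-a_L)_+$. Hence
\begin{align*}
-\theta_KG_{KL}-\theta_LG_{LK}
&=\theta_K(1-\theta_L)G_{LK}+\theta_L(1-\theta_K)G_{KL}\\
&\le\big[\theta_K(\xi-a_K)_++(1-\theta_K)(a_K-\xi)_+\big]\\
&\quad+\big[\theta_L(\xi-a_L)_++(1-\theta_L)(a_L-\xi)_+\big].
\end{align*}
The first bracket is the average of $R_K(\xi',\xi)$ over $x'\in K$. The second is
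the same quantity for $L$.

In ${\bf II}$, the factor multiplying $\rho(z)$ is at most the average over
$x'\in K$ of $d_{k_K}(\xi',\xi)$, and $d_{k_K}\le D_{k_K}$. Together with
\eqref{R2} this gives
\[
{\bf I}+{\bf II}\le\sum_K\frac1{|K|}\int_{\partial K}\int_K\int\rho(z)
\big[R_K(\xi,\xi)+R_K(\xi',\xi')+2D_{k_K}(\xi',\xi)\big]\,dz\,dx'\,dS(x).
\]
In the last term we put $y=x-z$ and $e=x'-x$, so that $|e|\le h_K$. It follows
that
\[
{\bf I}+{\bf II}\le\sum_K\int_{\partial K}
\Big[\bar R_K(x)+\frac1{|K|}\int_K\bar R_K+\frac2{|K|}\bar D_K(x)\Big]\,dS(x).
\]
By \eqref{rho}, the values of $\bar R_K$ and $\bar D_K$ on $\partial K$ are at most
$1+\alpha$ times their averages over $K$. Thus
\[
{\bf I}+{\bf II}\le\sum_K\int_K\Big((2+\alpha)\frac{|\partial K|}{|K|}\bar R_K
+4\frac{|\partial K|}{|K|^2}\bar D_K\Big).
\]
Finally, \eqref{cfl} gives $(2+\alpha)\tau|\partial K|\le|K|$. The right side of
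\eqref{split} is therefore nonpositive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:master}]
We first integrate \eqref{key}. This requires bounds on the two sides $s=0$ and
$n=0$ of its domain. Let $\mu=C_1\lambda$, so that $\lambda\le\mu$ and
$\mu\tau\le1$.

We apply Proposition \ref{prop:weight} with $\phi=\rho(\cdot-y)$ and the constant
solution $w^0(y)$, and we integrate in $y$. This gives
\[
E^n(0)\le e^{\mu t_n}E^0(0).
\]
Since $|\dv_xq|\le\lambda\eta$, inequality \eqref{eta} with $k=u_h^0(x)$ gives
\[
E^0(s)\le e^{(\mu+\gamma)s}E^0(0).
\]
Now let
\[
B^n(s)=2E^0(0)\,e^{(\gamma+\mu^2\tau)s}\cosh\big(\mu(s-t_n)\big).
\]
Then $E^n(s)\le B^n(s)$ if $n=0$ or $s=0$. Each of the two exponentials
$b^n(s)=e^{(\gamma+\mu^2\tau)s\pm\mu(s-t_n)}$ satisfies
\[
\frac{b^{n+1}-b^n}{\tau}+\partial_sb^{n+1}
=\Big(\gamma+\mu^2\tau-\frac{e^{\pm\mu\tau}-1\mp\mu\tau}{\tau}\Big)b^{n+1}
\ge\gamma b^{n+1}.
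\]
Hence, if $E^n\le B^n$, then $e^{(1/\tau-\gamma)s}(E^{n+1}-B^{n+1})$ is
nonincreasing by \eqref{key}, and so it is nonpositive. By induction $E^n\le B^n$
for all $n$. Taking $s=t_n$ we conclude that
\begin{equation}\label{first}
\cE(u_h^n,w(\cdot,t_n))\le2e^{C\lambda^2ht_n}\cE(u_h^0,w^0).
\end{equation}

Next we compare $w$ with $v(\cdot,t)=S(t)v^0$. Let
$H(z,t)=\int(w(x,t)-v(x-z,t))_+\,dx$. We use \eqref{kato} with
$\tilde w=v(\cdot-z)$ and $\tilde g=0$, together with the convexity inequality
\[
\vartheta(x)\big(w(x+e)-w(x)\big)\le(w(x+e)-v(x-z))_+-(w(x)-v(x-z))_+ .
\]
The result is $H(\cdot,t)\le H(\cdot,0)+\int_0^t\cL H(\cdot,s)\,ds$. Integrating
against $\rho$, and using \eqref{Lrho} and Gronwall's lemma, we find
\begin{equation}\label{second}
\cE(w(\cdot,t),v(\cdot,t))\le e^{\gamma t}\cE(w^0,v^0).
\end{equation}

It remains to combine the two bounds. The inequality
$\rho(z-y)\ge e^{-\lambda|y|}\rho(z)$ implies $\rho*\rho\ge c\rho$. Integrating
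\[
(f_1(x)-f_3(z))_+\le(f_1(x)-f_2(y))_++(f_2(y)-f_3(z))_+
\]
against $\rho(x-y)\rho(y-z)$, we obtain
$c\,\cE(f_1,f_3)\le\cE(f_1,f_2)+\cE(f_2,f_3)$. The theorem now follows from
\eqref{first} and \eqref{second}.
\end{proof}

\section{The proofs of Theorems \ref{th:main} and \ref{th:lip}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The assumptions are invariant under translations and under the change of sign of
the unknown. It is thus enough to prove the upper bound when $0\le u^0\le\omega$.

Fix $K$, $r$ and $t\in[t_n,t_{n+1})$. For a constant $c_2\in(0,c_0]$ to be chosen
below, set
\[
\kappa=\frac{r^2}{h(t+r)}\le\frac rh\qquad\text{and}\qquad
\lambda=\frac{c_2\kappa}{r}\le\frac{c_0}{h}.
\]
If $\kappa\le8/c_2$, then $\varepsilon\ge\omega$ for $C$ large, and there is
nothing to prove. We may therefore assume $\kappa>8/c_2$, in which case
\begin{equation}\label{small}
h\le r/8\qquad\text{and}\qquad1/\lambda\le r/8 .
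\end{equation}

We first reduce to compactly supported data. Let $x_K\in K$ and $R=2(C_1t+r)+h$,
and let $\tilde u_h$ be the numerical solution with datum $u^0\one_{B(x_K,R)}$.
Proposition \ref{prop:weight}, with $\phi(x)=e^{-|x-x_K|/h}$, yields
\[
|K|(u_K^n-\tilde u_K^n)_+\le C\omega\,e^{C_1t/h}\int_{|x-x_K|\ge R-h}\phi
\le C\omega h^Ne^{-r/h}\le C\omega h^Ne^{-\kappa}.
\]
This error is of the allowed size, and the truncation only lowers
$S(t)\ov u^0_r$. So we may assume that $u^0$ vanishes outside a ball of radius
$C(t+r)$.

We apply Theorem \ref{th:master} with $w^0=\ov u^0_{r/4}$ and $v^0=\ov u^0_{r/2}$.
By \eqref{small},
\[
u_h^0(x)\le w^0(y)\quad\text{and}\quad w^0(x)\le v^0(y)
\qquad\text{whenever }|x-y|\le r/8 .
\]
The three functions take values in $[0,\omega]$ and vanish outside a ball of
radius $C(t+r)$. Hence, by \eqref{rho},
\[
\cE(u_h^0,w^0)+\cE(w^0,v^0)\le C\omega(t+r)^Ne^{-\lambda r/16}.
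\]
Now $\lambda r=c_2\kappa$ and $\lambda^2ht_n\le c_2^2\kappa$. If $c_2$ is small
enough, depending only on $N$ and $\alpha$, the function $v=S(t_n)v^0$ satisfies
\begin{equation}\label{tail}
\cE(u_h^n,v)\le C\omega(t+r)^Ne^{-c_2\kappa/32}.
\end{equation}

Finally we turn \eqref{tail} into a pointwise bound. Let $V=S(t)\ov u^0_r$. The
infimum of $\ov u^0_r$ over $B(x,r/4)$ is at least $\ov u^0_{3r/4}(x)$, and
$t-t_n<\tau\le r/8$. Thus \eqref{speed} gives, for every $|z|\le r/4$,
\[
v^0(\cdot+z)\le\ov u^0_{3r/4}\le S(t-t_n)\ov u^0_r\quad\text{a.e.}
\]
Applying $S(t_n)$ we get $v(\cdot+z)\le V$ a.e. By Fubini's theorem and
\eqref{small}, it follows that $v(y)\le\essinf_KV$ for almost every $y$ within
distance $1/\lambda$ of $K$. Since $\int_{|z|\le1/\lambda}\rho\ge c$,
\[
\cE(u_h^n,v)\ge c\,|K|\,\big(u_K^n-\essinf_KV\big)_+ .
\]
Together with \eqref{tail} and $|K|\ge\alpha h_K^N$, this is the upper bound.
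\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lip}]
Let $r_h=C_*(h|\log h|)^{1/2}$ and note that $r_h\le C_*$. For $t\le T$ and
$r=r_h$, the remainder in Theorem \ref{th:main} is at most
\[
C\omega\,(T+C_*+1)^N\,h^{-pN+cC_*^2/(T+C_*)} .
\]
For $C_*$ large this is at most $\omega h$, for all $h\le1/2$. Hence, for every
bounded $u^0$ and all $t\le T$,
\begin{equation}\label{general}
S(t)\un u^0_{r_h}-\omega h\le u_h(\cdot,t)\le S(t)\ov u^0_{r_h}+\omega h
\quad\text{a.e. in }\R^N .
\end{equation}
If $u^0$ is Lipschitz, then
$u^0-\delta_h\le\un u^0_{r_h}\le\ov u^0_{r_h}\le u^0+\delta_h$, and
\eqref{sandwich} follows.

To prove \eqref{ae}, fix $t$ and let
$g_\delta=S(t)(u^0+\delta)-S(t)(u^0-\delta)$. This function is nonnegative and
nondecreasing in $\delta$, and $|u_h-u|(\cdot,t)\le g_{\delta_h}+\omega h$. By
\eqref{local}, the integral of $g_\delta$ over any ball is $O(\delta)$. Therefore
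$\sum_{j\ge1}2^jj^{-3/2}g_{2^{-j}}$ is finite almost everywhere. It follows that
$g_{\delta_h}(x)=o(\delta_h|\log\delta_h|^{3/2})$ for almost every $x$, which is
\eqref{ae}.
\end{proof}

\section{The proofs of Theorems \ref{th:unif} and \ref{th:char}}\label{sec:gnl}

We use the local oscillation estimate of Silvestre \cite{Sil}, in the following
form. Assume \eqref{gnl}. There are $C',\beta>0$ such that, if $v$ is an entropy
solution with values in $I$ in a space-time ball $B(\zeta,2\varrho)$ and $k\in I$,
then
\begin{equation}\label{degiorgi}
\esssup_{B(\zeta,\varrho)}\,(v-k)_\pm\le
C'\Big(\varrho^{-N-1}\int_{B(\zeta,2\varrho)}(v-k)_\pm\Big)^\beta .
\end{equation}

In both proofs we treat only the upper bound, the lower one being symmetric. Let
$v_h(\cdot,t)=S(t)\ov u^0_{r_h}$, with $r_h$ as in \eqref{general} for a time
interval containing the points under consideration. Then $v_h\ge u$.

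\begin{proof}[Proof of Theorem \ref{th:unif}]
The functions $v_h$ take values in $I$. Since $u^0$ is continuous almost
everywhere, $\ov u^0_{r_h}\to u^0$ in $L^1_{\rm loc}$. By \eqref{local}, $v_h\to u$
in $L^1_{\rm loc}$.

Let $\zeta=(x,t)$ and $0<2\varrho<t$. We use \eqref{degiorgi} for $v_h$ with
$k=\esssup_{B(\zeta,2\varrho)}u$. The right side tends to zero, and so
\begin{equation}\label{limsup}
\limsup_{h\to0}\ \esssup_{B(\zeta,\varrho)}v_h\le\esssup_{B(\zeta,2\varrho)}u .
\end{equation}
By \eqref{general} the same bound holds for $u_h$. As $u_h$ is constant on
space-time cells, its essential supremum over an open ball is its supremum.
Letting $\varrho\to0$ we get $\limsup u_h(x_h,s_h)\le u^*(x,t)$. The uniform
convergence follows by compactness, since $u_*=u^*$ outside $\mathcal J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:char}]
Let $X(t)=x_0+tA'(\xi)$. Choose $\varrho>0$ such that $u$ is Lipschitz, with
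constant $\ell$, in $\{|x-X(t)|\le2\varrho,\ 0\le t\le T+\varrho\}$. Let
$\Omega=\{|x-X(t)|<\varrho,\ 0<t<T\}$.

We claim that
\begin{equation}\label{tube}
\|v_h-u\|_{L^\infty(\Omega)}\to0 .
\end{equation}
Fix a small $t_*>0$. On $\Omega\cap\{t\le t_*\}$, \eqref{speed} gives
$0\le v_h-u\le\ell(r_h+3t_*)$. On $\Omega\cap\{t\ge t_*\}$ the convergence is
uniform. Indeed, this set is covered by finitely many arbitrarily small balls to
which \eqref{limsup} applies, and $u$ is Lipschitz there. Letting $h\to0$ and then
$t_*\to0$ proves \eqref{tube}.

Let $\Lambda_2$ be the maximum of $|A''|$ within distance $1$ of the range of
$u^0$. Set $\mu=(\ell+1)\Lambda_2$ and $W=u+\ell r_he^{\mu t}$. For small $h$,
\[
W_t+\dv A(W)=\mu\ell r_he^{\mu t}+\big(A'(W)-A'(u)\big)\cdot Du\ge0
\quad\text{a.e. in }\Omega .
\]
Since $W$ is Lipschitz, Kruzhkov's inequality shows that $P=(v_h-W)_+$ satisfies
\[
P_t+\dv(bP)\le0\ \text{ in }\Omega,\qquad
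b=\int_0^1A'\big(sv_h+(1-s)W\big)\,ds .
\]
Moreover $P(\cdot,0)=0$ in $B(x_0,\varrho)$ as soon as $r_h\le\varrho$. By
\eqref{tube},
\[
|b-A'(\xi)|\le\Lambda_2\big(\ell|x-X(t)|+o(1)\big)\quad\text{uniformly in }\Omega.
\]

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $[0,\varrho/2]$ and to $0$
on $[3\varrho/4,\infty)$, and let $\Psi=\psi(e^{\mu t}|x-X(t)|)$. Wherever
$\psi'\ne0$ we have $|x-X(t)|\ge\varrho e^{-\mu T}/2$. At such points, for small
$h$, $|b-A'(\xi)|\le\mu|x-X(t)|$. It follows that $\Psi_t+b\cdot D\Psi\le0$, and
so $\int P\Psi\,dx$ is nonincreasing in $t$.

We conclude that $v_h\le W$ in
$U=\{|x-X(t)|<\varrho e^{-\mu T}/2,\ 0\le t\le T\}$. In view of \eqref{general},
\[
u_h\le u+\ell e^{\mu T}r_h+\omega h\quad\text{in }U .
\]

If $u$ is Lipschitz in $\R^N\times[0,T]$, then $W$ is a supersolution in the whole
strip. The comparison principle gives $v_h\le W$ directly, without \eqref{tube}.
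\end{proof}

\section{The logarithmic factor}\label{sec:log}

One might expect \eqref{sandwich} to hold with $\delta_h=Ch^{1/2}$. This is false,
even for $N=1$ on a uniform grid. The reason is that a Lipschitz datum can develop
a contact discontinuity, to which the scheme then attaches a Gaussian tail.

\begin{proposition}
Let $N=1$, $A(u)=u+(u-1)_+$ and $u^0(x)=(3-|x|)_+$. Consider the upwind scheme on
the uniform grid with $h=1/j$, $j\in\mathbb N$, and $\tau=h/10$. Let
$\delta=\frac1{24}(h|\log h|)^{1/2}$. For all large $j$, there is an interval on
which
\[
u_h(\cdot,11)>S(11)(u^0+\delta)+\delta .
\]
\end{proposition}

Our assumptions hold here with $\Lambda=2$, $\alpha=1/5$ and $p=1$.

\begin{proof}
We first solve \eqref{scl} with datum $g=u^0+a$, where $0\le a\le1/10$. In the
variable $y=x-t$ the flux is $(u-1)_+$. The solution equals
\[
1+(g(y-t)-1)_+\ \text{ for }-2-a<y<Y(t),\qquad\text{and}\qquad
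g(y)\ \text{ otherwise},
\]
where $Y(t)\ge2+a$ is determined by
\[
\int_{2+a}^{Y(t)}(1-g(y))\,dy=\int_{Y(t)}^\infty(g(y-t)-1)_+\,dy .
\]
Indeed, differentiating this identity gives the Rankine-Hugoniot condition. The
only jump is downward and the flux is convex, so the solution is entropic.

The right side of the identity is at most $(2+a)^2$. Therefore
\[
Y(t)\le3+\frac{(2+a)^2}{1-a}-\frac{1-a}2\le\frac{13}2+10a ,
\]
with equalities when $a=0$ and $t=10$. Consequently
\begin{equation}\label{exact}
S(10)u^0=1\ \text{ on }(8,\tfrac{33}2),\qquad
S(11)(u^0+\delta)=\delta\ \text{ on }(\tfrac{35}2+10\delta,\infty).
\end{equation}

By Kuznetsov's estimate \cite{Kuz},
$\|u_h(\cdot,10)-S(10)u^0\|_{L^1}\le C_0h^{1/2}$ with $C_0$ independent of $h$.
Let $f_i\in[0,1]$ be the value of $\min(u_h(\cdot,10),1)$ in the $i$th cell. By
\eqref{exact}, the sum of the $f_i$ over the cells which meet
$(\frac{33}2-(C_0+1)h^{1/2},\frac{33}2)$ is at least $h^{-1/2}$.

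For values in $[0,1]$ the scheme is the linear map
$f_i\mapsto\frac9{10}f_i+\frac1{10}f_{i-1}$. By monotonicity, if $x$ is in the
cell of index $i'$, then
\[
u_h(x,11)\ge\sum_if_i\,\mathbb P(Z=i'-i),
\]
where $Z$ is binomial with parameters $10j$ and $1/10$.

Let $x\in(\frac{35}2+10\delta,\frac{35}2+11\delta)$. For the cells $i$ singled out
above and $j$ large, we have $|i'-i-j|\le12\delta/h=o(j^{2/3})$. In this range the
de Moivre-Laplace theorem gives $\mathbb P(Z=j+l)\ge cj^{-1/2}e^{-l^2/j}$. Hence
\[
u_h(x,11)\ge c\,e^{-144\delta^2/h}=c\,h^{1/4}.
\]
This exceeds $2\delta$ for $j$ large, and the claim follows from \eqref{exact}.
\end{proof}

\end{document}
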